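# The quantum Feigin–Frenkel theorem and Wakimoto realizations for all simple Lie algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathfrak g$ be any complex simple Lie algebra and let $\hbar$ be formal. We express the Drinfeld currents of the quantum affine algebra, and of the centrally extended Yangian double, through vertex operators of the *undeformed* affine vertex algebra and one explicit Cartan exponential. This holds at every level, including the critical one. Hence the smooth completion of either algebra is isomorphic to $\widetilde U(\hat{\mathfrak g})[[\hbar]]$. This determines its centre, answering a question of Frenkel and Reshetikhin for formal $\hbar$. It also gives Wakimoto realizations for every $\mathfrak g$ at every level.

## 1. Introduction

Feigin and Frenkel identified the centre of the completed enveloping algebra of $\hat{\mathfrak g}$ at the critical level with the classical $W$-algebra of the Langlands dual ${}^L\mathfrak g$. Their main tool was the Wakimoto realization (see [Fr]). Frenkel and Reshetikhin [FR, §1.2] asked for a description of the centre of the completed quantum affine algebra and of its spectrum. Their approach requires a Wakimoto realization of the Drinfeld currents. Both problems also arise for the Yangian double.

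**Previous results.** The best results known to me are the following.

- Central elements of quantum affine algebras were constructed in [RS]. Ding and Etingof [DE] showed that they generate the singular vectors of generic critical Verma modules. Their Poisson brackets in type $A$ were computed in [FR]. These results do not determine the whole centre.
- For Yangian doubles in the $R$-matrix presentation, the invariants of the critical vacuum module are known in type $A$ [JKMY] and type $B$ [BJK]. Families of central elements of the completed algebra are known in the classical types [JKMY, BJK, FJ].
- Wakimoto realizations at arbitrary level are known in type $A$ [AOS, DHHZ].
- Etingof and Kazhdan [EK] proved that quantization does not change category $\mathcal O$ of a symmetrizable Kac–Moody algebra, nor the completion attached to that category. We use this result. It does not cover general smooth modules or Yangian doubles, and highest weight modules see only opers with regular singularity.
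- Kong and Li [K2, KL] described restricted modules of both algebras by nonlocal quantum vertex algebras. Kong [K3] related these to each other by a twist.

**What is new.** Theorem 1 identifies both completed quantum algebras with the classical one, for every $\mathfrak g$ and every level. Corollaries 2–4 give the full centre with its Poisson structure, the Wakimoto realization, and the invariants of the Yangian vacuum module.

**The idea.** In his quantization of parafermion vertex algebras, Kong [K1] multiplies $Y(x_i^+,z)x_i^-$ by an exponential of the Cartan field. This removes the braiding. The dressed vectors generate an ordinary $\hbar$-adic vertex algebra, which he identifies by reduction modulo $\hbar$.

We dress each current separately, using only annihilation modes (compare also [DF]). This removes the braiding from the whole algebra, without passing to a commutant or dividing by the level. The result is an ordinary vertex algebra deforming the affine one. We then use the Sugawara vector to prove that the deformation is trivial.

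**Scope.** The parameter $\hbar$ is formal and the affine algebras are untwisted. The vectors in Theorem 1 are obtained recursively, not in closed form. I do not prove that the particular elements of [RS] generate the centre.

## 2. Statement of results

Let $(a_{ij})$ be the Cartan matrix of $\mathfrak g$, with coprime symmetrizers $d_i$. Normalize the invariant form by $(\alpha_i,\alpha_j)=b_{ij}:=d_ia_{ij}$, and identify $\mathfrak h$ with $\mathfrak h^*$. Choose root vectors $e_i^\pm$ with $[e_i^+,e_i^-]=\alpha_i$. The bracket of $\hat{\mathfrak g}$ is
$$[at^m,a't^n]=[a,a']t^{m+n}+m\delta_{m,-n}(a,a')c.$$
Put
$$R=\mathbb C[c],\qquad R_N=R[\hbar]/(\hbar^N),\qquad q=e^\hbar,\qquad \kappa=c+h^\vee\max_i d_i .$$
The critical level is $\kappa=0$.

We treat two cases together.

| | trigonometric | rational |
|---|---|---|
| $A(z)$ | $\sum A_nz^{-n}$ | $\sum A_nz^{-n-1}$ |
| $A^>(z)$ | $\frac12A_0+\sum_{n>0}A_nz^{-n}$ | $\sum_{n\ge0}A_nz^{-n-1}$ |
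| $\partial_z$ | $z\,d/dz$ | $d/dz$ |
| $\tau_sz=e^{s\hbar\partial}z$ | $q^sz$ | $z+s\hbar$ |
| $\delta=\delta(z,w)$ | $\sum w^nz^{-n}$ | $\sum w^nz^{-n-1}$ |
| $f(u)$ | $2\sinh(u/2)$ | $u$ |

Put $A^<=A-A^>$, and let $\delta^>,\delta^<$ be the halves of $\delta$ in the variable $z$. Both are killed by $\partial_z+\partial_w$, and $\delta^<(z,w)=\delta^>(w,z)$. When $i,j$ are understood, write
$$b=b_{ij},\qquad D=\hbar\partial_z,\qquad B=\frac{\sinh(bD)}{D},\qquad p_b(z,w)=\tau_{-b/2}z-\tau_{b/2}w .$$
Note that $p_b(w,z)=-p_{-b}(z,w)$. Divisions by $\hbar$ are always carried out in universal power series, before reduction modulo $\hbar^N$.

Let $\mathcal U_N$ be the $R_N$-algebra generated by the modes of $h_i(z)$ and $x_i^\pm(z)$, with the following relations. Here $\psi_i^+=\exp(2\hbar h_i^>)$ and $\psi_i^-=\exp(-2\hbar h_i^<)$.

**(Q1)** $[h_i^>(z),h_j^>(w)]=[h_i^<(z),h_j^<(w)]=0$, and
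$$[h_i^>(z),h_j^<(w)]=-\hbar^{-1}B\sinh(cD)\,\delta^>.$$

**(Q2)**
$$[h_i^>(z),x_j^\pm(w)]=\pm(Be^{\pm cD/2}\delta^>)\,x_j^\pm(w),\qquad [h_i^<(z),x_j^\pm(w)]=\pm(Be^{\mp cD/2}\delta^<)\,x_j^\pm(w).$$

**(Q3)**
$$[x_i^+(z),x_j^-(w)]=\frac{\delta_{ij}}{2\hbar}\Big(\delta(z,\tau_cw)\psi_i^+(\tau_{c/2}w)-\delta(z,\tau_{-c}w)\psi_i^-(\tau_{-c/2}w)\Big).$$

**(Q4)**
$$p_{\pm b}(z,w)\,x_i^\pm(z)x_j^\pm(w)=p_{\mp b}(z,w)\,x_j^\pm(w)x_i^\pm(z).$$

**(Q5)** For $i\ne j$ and $m=1-a_{ij}$,
$$\Sigma:=\sum_{\sigma\in S_m}\sum_{r=0}^m(-1)^r\binom mr x_i^\pm(z_{\sigma1})\cdots x_i^\pm(z_{\sigma r})\,x_j^\pm(w)\,x_i^\pm(z_{\sigma(r+1)})\cdots x_i^\pm(z_{\sigma m})=0 .$$
The binomial coefficients are Gaussian in $q^{d_i}$ in the trigonometric case and ordinary in the rational case.

Up to normalization, $\mathcal U=\varprojlim\mathcal U_N$ is the quantum affine algebra in Drinfeld's presentation in the trigonometric case. In the rational case it is the centrally extended Yangian double [Kh, Io].

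A *field* on $M$ is an element of $\operatorname{Hom}(M,M((z)))$. A *smooth* $\mathcal U$-module is a $\mathcal U_N$-module, for some $N$, on which the $h_i(z)$ and $x_i^\pm(z)$ are fields. Let $I_p$ be the left ideal generated by their modes of index $\ge p$. Put $U=U(\hat{\mathfrak g})$ and
$$\widetilde{\mathcal U}=\varprojlim_{N,p}\mathcal U_N/I_p,\qquad \widetilde U=\varprojlim_p U/U\,t^p\mathfrak g[t].$$

The modules $\mathcal U_N/I_p$ are smooth. Indeed, if all high modes kill $v$, the same holds for $yv$ for each generator $y$. For pairs governed by (Q1)–(Q3), the commutator of $y$ with a high mode kills $v$. In $x^\pm_{i,n}x^\pm_{j,n'}v$ with $n$ large, each use of (Q4) lowers $n$ by one and either raises $n'$ or produces a factor $\hbar$.

Consequently $\widetilde{\mathcal U}$ is the algebra of natural operators on smooth modules, topologized by annihilators of vectors. Likewise $\widetilde U[[\hbar]]$ is the algebra of natural operators on smooth $\hat{\mathfrak g}$-modules over the rings $R_N$. A subscript $\ell$ denotes the same constructions with $c=\ell\in\mathbb C$.

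Let $V=U/U\mathfrak g[t]=\bigoplus_{n\ge0}V_n$ be the affine vertex algebra over $R$, with translation $T$ and grading $L_0$. Let $C$ be the $R$-linear automorphism of $V$ defined by
$$C\mathbf 1=\mathbf 1,\qquad C\,y(e^t-1)=y(t)\,C\quad\text{for }y\in\mathfrak g((t)).$$
For $v\in V$ put
$$v(z)=Y(z^{L_0}Cv,z)\ \ \text{(trigonometric)},\qquad v(z)=Y(v,z)\ \ \text{(rational)}.\tag{1}$$

**Theorem 1.** *There are vectors $H_i,X_i^\pm\in\prod_{n\ge0}\hbar^nV_{n+1}$ with constant terms $\alpha_i,e_i^\pm$, and scalars $\nu_i\in\hbar R[[\hbar]]$, such that the formulas*
$$h_i^<(z)+\cosh(cD)\,h_i^>(z)+\nu_i=H_i(z),\qquad x_i^\pm(z)=X_i^\pm(z)\exp\big(\hbar\,h_i^>(\tau_{\mp c/2}z)\big)\tag{2}$$
*identify smooth $\mathcal U_N$-modules with smooth $\hat{\mathfrak g}$-modules over $R_N$, for every $N$. They define isomorphisms of topological algebras*
$$\widetilde{\mathcal U}\cong\widetilde U[[\hbar]],\qquad \widetilde{\mathcal U}_\ell\cong\widetilde U_\ell[[\hbar]]\quad(\ell\in\mathbb C),$$
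*equal to the identity modulo $\hbar$. The same vectors serve in both cases, and $\nu_i=0$ in the rational case.*

For example, for $\mathfrak{sl}_2$ the vectors $H=\alpha$ and $X^\pm=e^\pm-\frac\hbar2\alpha_{(-1)}e^\pm$ work modulo $\hbar^2$.

**Corollary 2 (the centre).** *At a noncritical level the centre of $\widetilde{\mathcal U}_\ell$ is $\mathbb C[[\hbar]]$. At the critical level it is isomorphic to*
$$\operatorname{Fun}\operatorname{Op}_{{}^L\mathfrak g}(D^\times)[[\hbar]],$$
*where $\operatorname{Op}_{{}^L\mathfrak g}(D^\times)$ is the space of opers on the punctured disc. The Poisson bracket obtained by varying the level corresponds, up to normalization, to that of the classical $W$-algebra of ${}^L\mathfrak g$.*

**Corollary 3 (Wakimoto realization).** *At every level, $\mathcal U$ is realized by one $\beta\gamma$-pair for each positive root and $\operatorname{rank}\mathfrak g$ bosons. In (2), each $\hbar$-coefficient of $H_i(z)$ and $X_i^\pm(z)$ becomes a finite normally ordered differential polynomial in these free fields, with coefficients in $\mathbb C[z]$. Every classical Wakimoto module $M$ deforms to a $\mathcal U$-module $M[[\hbar]]$.*

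**Corollary 4 (Yangian doubles).** *The completed Yangian double is isomorphic to the completed quantum affine algebra at every level. In the critical Yangian vacuum module $\varprojlim_N\mathcal U_N/(I_0+\kappa\mathcal U_N)$, the vectors killed by all nonnegative modes form $\mathfrak z(\hat{\mathfrak g})[[\hbar]]$. Here $\mathfrak z(\hat{\mathfrak g})$ is the Feigin–Frenkel centre of $V/\kappa V$.*

## 3. Standard tools

**(A) Local fields** [Li1, Li2]. Fields $A,A'$ are *local* if $(z-w)^n[A(z),A'(w)]=0$ for some $n$. Pairwise local fields generate a vertex algebra of fields, with $T=\partial$ and
$$(Y(A,u)A')(w)=(e^{u\partial}w-w)^{-n}\big[(z-w)^nA(z)A'(w)\big]_{z=e^{u\partial}w}.$$
A *representation* of a vertex algebra over $R_N$ is an $R_N$-linear homomorphism to such an algebra of $R_N$-linear fields.

Let $\iota_{z,w}$ denote expansion in $|z|>|w|$. For $\varphi\in R_N[z^{\pm1},w^{\pm1},(z-w)^{-1}]$, taking the residue at $z=w$ in the coordinate $u$ gives
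$$\iota_{z,w}\varphi\,A(z)A'(w)-\iota_{w,z}\varphi\,A'(w)A(z)=\operatorname{Res}_u\delta(z,e^{u\partial}w)\,\varphi(e^{u\partial}w,w)\,(Y(A,u)A')(w).\tag{3}$$
So the left side and the singular part of $\varphi\,Y(A,u)A'$ determine each other.

**(B) The affine vertex algebra.** Garland's presentation of $\hat{\mathfrak g}$ (see [K1, §3]) says that $\mathcal U_1=U$. Representations of $V\otimes_RR_N$ are the smooth $\hat{\mathfrak g}$-modules over $R_N$, with $v$ acting by (1). The trigonometric formula in (1) is the change of variable $t=e^u-1$. In that case, on the module $V$,
$$v(w)\mathbf 1=w^{L_0}e^TCv.\tag{4}$$
In particular this representation is faithful.

The Sugawara vector $S\in V_2$ satisfies $S_{(n+1)}=\kappa L_n$ for $n\ge-1$, where the $L_n$ preserve $V$ and $L_{-1}=T$. The operator $T$ is injective on $V_n$ for $n>0$.

**(C) The quantum vacuum module.** The trigonometric $\mathcal U$ is the Drinfeld–Jimbo algebra [Be, Da], a flat deformation of $U$ with a triangular decomposition. Parabolic induction from the trivial representation gives a graded module $W$ that is topologically free over $R[[\hbar]]$, with $W/\hbar W=V$. Each $W_N=W/\hbar^NW$ is smooth.

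A bar denotes reduction modulo $\kappa$. We need the following fact:
$$\operatorname{End}_{\mathcal U}\bar W\to\operatorname{End}_{\mathcal U}\bar W_N\quad\text{is surjective for every }N.\tag{5}$$

By [EK, Theorem 4.2] there is a $\mathbb C[[\hbar]]$-linear equivalence $\mathcal O[[\hbar]]\to\mathcal O_\hbar$ preserving weight spaces and Verma modules. It sends $\bar V[[\hbar]]$ to a highest weight module with the same character, hence to $\bar W$. So the singular vectors of a given weight in $\bar W$ form a saturated submodule whose rank is the classical dimension. Therefore every singular vector of $\bar V$ lifts.

Endomorphisms correspond to singular vectors of $\mathfrak h$-weight zero. This gives (5) for $N=1$, and the general case follows by successive approximation.

**(D) Extremal vectors.** Let $\beta$ be a nonzero sum of simple roots. In a locally finite $\mathfrak g$-module, a vector of weight $\pm\beta$ killed by all $e_k^\mp$ is zero, because $-\beta$ is not dominant.

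## 4. Dressing

Let $\mathcal C'$ be the category of modules over the rings $R_N$ with fields $h_i,x_i^\pm$ satisfying (Q1)–(Q4). Until Section 8 we replace (Q5) by a wheel condition, in the manner of Feigin–Odesskii and Enriquez [En].

Fix a sign and $i\ne j$. Put $m=1-a_{ij}$ and $z_{m+1}=w$. Give $z_1,\dots,z_m$ the colour $i$ and $z_{m+1}$ the colour $j$. Let $p_{rs}$ be the polynomial $p_{\pm b}$ for the colours of $z_r$ and $z_s$. On $M\in\mathcal C'$ define
$$P=\prod_{r<s\le m+1}p_{rs}(z_r,z_s)\;x_i^\pm(z_1)\cdots x_i^\pm(z_m)\,x_j^\pm(w).$$
By (Q4), the analogous expression for any other ordering of the variables is $P$ times the sign of the permutation. So $P$ maps $M$ to $M((z_1,\dots,z_m,w))$ and is skew in $z_1,\dots,z_m$. Put
$$\mathcal N=P\Big/\prod_{r<s\le m}(z_r-z_s),\qquad \Omega(w)=\mathcal N\big|_{z_r=\tau_{(m+1-2r)d_i}w\ \ (1\le r\le m)}.$$
Let $\mathcal C\subset\mathcal C'$ be the full subcategory on which all the fields $\Omega$ vanish.

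**Definition.** Let $\mathcal V_N$ be the vertex algebra over $R_N$ generated by $H_i,X_i^\pm$ with the relations below. In them $D=\hbar\,d/du$, the sign $\sim$ means equality of singular parts in $u$, and $\rho_{ij}(u)=u(1-b^2\hbar^2/u^2)^{1/2}$.

**(V1)** $Y(H_i,u)H_j\sim-\big(\hbar^{-1}B\sinh(cD)\cosh(cD)\,u^{-1}\big)\mathbf 1$.

**(V2)** $Y(H_i,u)X_j^\pm\sim\pm\big(B\cosh(cD)e^{\pm cD/2}u^{-1}\big)X_j^\pm$.

**(V3)**
$$\Big(\frac{u-c\hbar-b\hbar}{u-c\hbar+b\hbar}\Big)^{1/2}Y(X_i^+,u)X_j^-\sim\frac{\delta_{ij}}{2\hbar}\Big(\frac{\mathbf 1}{u-c\hbar}-\frac{e^{-c\hbar T/2}\exp(-2\hbar H_{i(-1)})\mathbf 1}{u+c\hbar}\Big).$$

**(V4)** $u^{-\delta_{ij}}\rho_{ij}(u)\,Y(X_i^\pm,u)X_j^\pm\sim0$.

**(V5)** For $i\neq j$, the series
$$\prod_{r<s}\frac{\rho_{ii}(u_r-u_s)}{u_r-u_s}\prod_r\rho_{ij}(u_r)\;Y(X_i^\pm,u_1)\cdots Y(X_i^\pm,u_m)X_j^\pm$$
vanishes at $u_r=(m+1-2r)d_i\hbar$.

By (V4), the last series is symmetric and regular in $u_m$. It is therefore a power series, so (V5) makes sense. Relations (V1)–(V4) bound the pole orders between generators, so $\mathcal V_N$ exists as a quotient of a free vertex algebra [Ro].

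Give the generators conformal weight $1$, give $\hbar$ weight $-1$, and give $c$ weight $0$. All the relations are homogeneous, so $\mathcal V_N$ is graded.

**Proposition 5.** *For suitable $\nu_i$, in either case, (2) identifies the objects of $\mathcal C$ killed by $\hbar^N$ with the representations of $\mathcal V_N$.*

*Proof.* Put
$$G_i=h_i^<+\cosh(cD)h_i^>,\qquad E_i^\pm(z)=\exp\big(-\hbar h_i^>(\tau_{\mp c/2}z)\big),\qquad X_i^\pm=x_i^\pm E_i^\pm .$$
The operators $E_i^\pm(z)$ and their inverses send vectors to Laurent polynomials. So $(h,x)\mapsto(G,X)$ is an invertible transformation of fields. We will take $H_i=G_i+\nu_i$, and we translate the relations in turn.

*Relations (Q1) and (Q2).* Taking halves shows that (Q1) is equivalent to
$$[G_i(z),G_j(w)]=-\hbar^{-1}B\sinh(cD)\cosh(cD)\,\delta .$$
Given (Q1), we have
$$[h_i^<(z),E_j^\pm(w)]=\big(B\sinh(cD)e^{\pm cD/2}\delta^<\big)E_j^\pm(w).$$
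Since $e^{\mp cD}\pm\sinh(cD)=\cosh(cD)$, relation (Q2) is then equivalent to
$$[G_i(z),X_j^\pm(w)]=\pm\big(B\cosh(cD)e^{\pm cD/2}\delta\big)X_j^\pm(w).$$
By (3), these two commutators amount to locality together with (V1) and (V2).

Put $g=p_{-b}/p_b$. Then $g\equiv1$ modulo $\hbar$, $g(w,z)=g(z,w)^{-1}$, and $\iota_{z,w}g=\exp(2\hbar B\delta^>)$. For signs $\epsilon,\eta$, relation (Q2) gives
$$E_i^\epsilon(z)\,x_j^\eta(w)=\iota_{z,w}\,g(\tau_{(\eta-\epsilon)c/2}z,w)^{-\eta/2}\;x_j^\eta(w)E_i^\epsilon(z).\tag{6}$$
Modulo $\hbar^N$, these powers of $g$ are rational functions with poles only at $z=w$.

*Relation (Q4).* Multiply it on the right by $E_i^\pm(z)E_j^\pm(w)$. By (6) it becomes
$$\iota_{z,w}\varrho\;X_i^\pm(z)X_j^\pm(w)=\iota_{w,z}\varrho\;X_j^\pm(w)X_i^\pm(z),\qquad \varrho=p_bg^{1/2}=p_{-b}g^{-1/2}.$$
At $z=e^{u\partial}w$, the function $\varrho$ is $\rho_{ij}(u)$ times an invertible power series. If $i=j$, the common value of the two sides is skew in $z,w$, so it vanishes at $u=0$. Thus (Q4) is equivalent to locality together with (V4).

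*Relation (Q3).* Multiply it on the right by $E_i^+(z)E_j^-(w)$. By (6), its left side becomes the left side of (3) for $X_i^+,X_j^-$ and $\varphi=g(z,\tau_cw)^{-1/2}$. At $z=\tau_cw$ the two dressing factors cancel $\psi_i^+$. So its right side becomes
$$\frac{\delta_{ij}}{2\hbar}\Big(\delta(z,\tau_cw)-\delta(z,\tau_{-c}w)\,\Phi_i(\tau_{-c/2}w)\Big),\qquad \Phi_i=e^{-2\hbar G_i^<}e^{-2\hbar G_i^>}.$$
Hence (Q3) is equivalent to locality together with
$$\Big(\frac{f(u-c\hbar-b\hbar)}{f(u-c\hbar+b\hbar)}\Big)^{1/2}Y(X_i^+,u)X_j^-\sim\frac{\delta_{ij}}{2\hbar}\Big(\frac{\mathbf 1}{u-c\hbar}-\frac{e^{-c\hbar T/2}\Phi_i}{u+c\hbar}\Big).\tag{7}$$

Let $f_0(u)=f(u)/u$, an even invertible power series. Multiply (7) by the invertible power series
$$\big(f_0(u-c\hbar+b\hbar)/f_0(u-c\hbar-b\hbar)\big)^{1/2}.$$
The left side becomes that of (V3). For $i=j$, the multiplier equals $1$ at $u=c\hbar$, and equals some $\mu_i\in1+\hbar^2R[[\hbar]]$ at $u=-c\hbar$. So on the right side $\Phi_i$ is replaced by $\mu_i\Phi_i$.

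Let $\gamma_i\in R[[\hbar]]$ be the coefficient of $u^0$ in the rational function $[G_i^>(z),G_i^<(w)]$, evaluated at $z=e^{u\partial}w$. Wick's formula gives
$$G_{i(-1)}{:}G_i^n{:}={:}G_i^{n+1}{:}+n\gamma_i\,{:}G_i^{n-1}{:},$$
and therefore $\Phi_i=e^{-2\hbar^2\gamma_i}\exp(-2\hbar G_{i(-1)})\mathbf 1$. Set
$$\nu_i=\hbar\gamma_i-\frac{\log\mu_i}{2\hbar}.$$
Then $\mu_i\Phi_i=\exp(-2\hbar H_{i(-1)})\mathbf 1$, so (7) is equivalent to (V3). In the rational case $\gamma_i=0$ and $\mu_i=1$, so $\nu_i=0$.

*The wheel condition.* By (6),
$$\mathcal N\prod_rE_i^\pm(z_r)\,E_j^\pm(w)=\prod_{r<s}\frac{\varrho_{ii}(z_r,z_s)}{z_r-z_s}\prod_r\varrho_{ij}(z_r,w)\;X_i^\pm(z_1)\cdots X_i^\pm(z_m)X_j^\pm(w).$$
Iterating the definition of $Y$ in (A), the expansion of this expression at $z_r=e^{u_r\partial}w$ is the series in (V5) times an invertible power series. So $\Omega=0$ is equivalent to (V5). ∎

## 5. Flatness

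**Lemma 6.** *In the trigonometric case, each $W_N$ lies in $\mathcal C$.*

*Proof.* We work on the torsion-free module $W$ and take the sign $+$. The other sign is the same with $b$ replaced by $-b$.

Put $\Psi_i^\pm(z)=\psi_i^\pm(\tau_{\mp c/2}z)$. Relations (Q2) and (Q3) give
$$2\hbar\,[x_i^+(z),x_{k,0}^-]=\delta_{ik}\big(\Psi_i^+(z)-\Psi_i^-(z)\big),$$
$$p_b(z,w)\,\Psi_i^\pm(z)x_j^+(w)=-p_b(w,z)\,x_j^+(w)\Psi_i^\pm(z).$$
In $2\hbar[P,x_{k,0}^-]$, move each $\Psi^+$ to the right and each $\Psi^-$ to the left. We obtain a signed sum of terms
$$\prod_{s\ne r}p_{rs}(z_s,z_r)\;P_{\hat r}\,\Psi_k^+(z_r)\qquad\text{and}\qquad\prod_{s\ne r}p_{rs}(z_r,z_s)\;\Psi_k^-(z_r)\,P_{\hat r},$$
where $P_{\hat r}$ is $P$ with the variable $z_r$ omitted. On any vector, modulo $\hbar^N$, these are Laurent series in all the variables jointly. So we may make the substitution that defines $\Omega$.

After that substitution,
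$$z_r=\tau_{b_{ii}}z_{r+1}\ \ (r<m),\qquad z_m=\tau_{b_{ij}}z_{m+1},\qquad z_{m+1}=\tau_{b_{ij}}z_1 .$$
So $p_{r,r+1}(z_r,z_{r+1})=0$ for every $r$ modulo $m+1$, and every term above vanishes. The Vandermonde factor becomes a nonzero scalar times a power of $w$. Hence $\Omega$ commutes with all $x_{k,0}^-$.

Suppose a mode of $\Omega$ is nonzero. Its leading $\hbar$-coefficient is a nonzero $R$-linear operator on $V$, of weight $m\alpha_i+\alpha_j$, commuting with all $e_k^-$. Each $\operatorname{Hom}_R(V_n,V)$ is a locally finite $\mathfrak g$-module, so this contradicts (D). ∎

**Proposition 7.** *We have $\mathcal V_1=V$. For $n<N$, multiplication by $\hbar^n$ gives an isomorphism $V\to\hbar^n\mathcal V_N/\hbar^{n+1}\mathcal V_N$.*

*Proof.* Modulo $\hbar$, relations (V1)–(V4) are operator products satisfied by $\alpha_i,e_i^\pm$ in $V$, and (V5) reads $(X_{i(0)}^\pm)^mX_j^\pm=0$. So $\mathcal V_1$ maps onto $V$. Conversely, these relations give Garland's relations for the modes acting on $\mathcal V_1$. Thus $\mathcal V_1$ is a $\hat{\mathfrak g}$-module generated by $\mathbf 1$, and $\mathbf 1$ is killed by $\mathfrak g[t]$. This gives the inverse map.

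Multiplication by $\hbar^n$ is clearly surjective. By Lemma 6 and Proposition 5, $\mathcal V_N$ is represented on the free $R_N$-module $W_N$. If $v\in V$ lies in the kernel, then $v(z)$ acts as zero on $\hbar^nW_N/\hbar^{n+1}W_N\cong V$. By (4), $v=0$. ∎

In particular $\mathcal V_N$ is free over $R$, and Proposition 7 remains true modulo $\kappa$.

## 6. Central vectors lift at the critical level

A vector $s$ is *central* if $s_{(n)}=0$ for all $n\ge0$. The next lemma prevents poles at $\kappa=0$ in Theorem 1.

**Lemma 8.** *Every central vector $s\in\bar{\mathcal V}_N$ lifts to a central vector of $\bar{\mathcal V}_{N+1}$.*

*Proof.* Choose a lift $\tilde s$, and lifts $\tilde a$ depending linearly on $a\in\mathfrak g$. The $\tilde a$ generate $\bar{\mathcal V}_{N+1}$. For $n\ge0$ write
$$\tilde a_{(n)}\tilde s=\hbar^N\theta(at^n).$$
This defines a linear map $\theta:\mathfrak g[[t]]\to\bar V$ vanishing on some $t^p\mathfrak g[[t]]$. It suffices to find $v\in\bar V$ with $\theta(y)=yv$ for all $y$, since then $\tilde s-\hbar^Nv$ is central.

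Use the trigonometric representation on $\bar W_{N+1}$. The modes of $s(w)$ are $\mathcal U$-endomorphisms of $\bar W_N$. By (5),
$$\tilde s(w)=s'(w)+\hbar^N\xi(w),$$
where the coefficients of $s'$ are $\mathcal U$-endomorphisms and those of $\xi$ are linear operators on $\bar V$. Commuting with $\tilde a(z)$ and using (3) gives
$$[at^n,\xi(w)]=w^n\,\theta(ae^{nt})(w).$$
For $n\ge0$, apply this to $\mathbf 1$ and use (4):
$$(at^n)\,\xi(w)\mathbf 1=w^{n+L_0}e^TC\,\theta(ae^{nt}).$$

Let $\xi_l$ be the weight $l$ part of the coefficient of $w^l$ in $\xi(w)\mathbf 1$. Put $\eta=e^{-T}\sum_l\xi_l\in\prod_l\bar V_l$. Since $e^{-T}(at^n)e^T=a(1+t)^n$, and the $(1+t)^n$ span $\mathbb C[t]$, we obtain
$$y(t)\,\eta=C\,\theta\big(y(e^t-1)\big)\qquad\text{for all }y\in\mathfrak g[t].\tag{8}$$

The right side has bounded weight and vanishes for $y\in t^p\mathfrak g[t]$. Taking $y=at^n$ and comparing weights, we see that $\mathfrak g[t]$ kills all components of $\eta$ of large weight. Discard these components. Then $\eta\in\bar V$, and (8) holds for all $y\in\mathfrak g[[t]]$. By the definition of $C$, the vector $v=C^{-1}\eta$ has the required property. ∎

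## 7. The dressed algebra is undeformed

**Lemma 9.** *Let $\mathsf d$ be an $R$-linear derivation of the vertex algebra $V$ that raises weights by $n>0$. Then $\kappa\,\mathsf d=v_{(0)}$ for some $v\in V_{n+1}$ that is central modulo $\kappa$.*

*Proof.* Put $y=\mathsf dS\in V_{n+2}$. For $j\ge0$ we have $y_{(j)}=\kappa[\mathsf d,L_{j-1}]$. Derivations commute with $T$, so $y_{(0)}=0$. Also $y_{(1)}=-n\kappa\,\mathsf d$. Skew-symmetry gives
$$0=y_{(0)}S=\kappa\,T\Big(-y+L_0y-\tfrac12TL_1y+\tfrac16T^2L_2y-\cdots\Big).$$
Hence $(n+1)y\in TV$, and we can write $y=nTv$ with $v\in V_{n+1}$. Then $y_{(j+1)}=-n(j+1)v_{(j)}$. So $v_{(0)}=\kappa\,\mathsf d$, and every $v_{(j)}$ with $j\ge0$ is divisible by $\kappa$. ∎

**Proposition 10.** *There are compatible isomorphisms $\mathcal V_N\cong V\otimes_RR_N$ of graded vertex algebras over $R_N$, starting from the identification in Proposition 7.*

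*Proof.* Suppose $\mathcal V_N$ has been identified with $V\otimes_RR_N$. We lift this identification to $\mathcal V_{N+1}$. By Proposition 7, the kernel of $\mathcal V_{N+1}\to\mathcal V_N$ is $\hbar^NV$. Its part of weight $l$ is $\hbar^NV_{l+N}$.

*Step 1: a Sugawara vector.* By Lemma 8, $S\in\mathcal V_N$ has a lift $\tilde S$ that is central modulo $\kappa$. Passing to a homogeneous component, we may assume that $\tilde S$ has weight $2$. Since $\mathcal V_{N+1}$ is free over $R$, the operators $\kappa^{-1}\tilde S_{(j)}$ are defined for $j\ge0$.

Both $\kappa^{-1}\tilde S_{(0)}$ and $T$ are derivations, and they agree modulo $\hbar^N$. Hence
$$\kappa^{-1}\tilde S_{(0)}=T+\hbar^N\mathsf d,$$
where $\mathsf d$ is a derivation of $V$ raising weights by $N+1$. Take $v$ from Lemma 9 and replace $\tilde S$ by $\tilde S-\hbar^Nv$. The new vector has the same properties, and now $\tilde S_{(0)}=\kappa T$.

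*Step 2: a dilation commuting with $\hbar$.* Put $\Lambda=\kappa^{-1}\tilde S_{(1)}$. It is $R_{N+1}$-linear, preserves weights and kills $\mathbf 1$. Modulo $\hbar^N$ it equals $L_0\otimes1$. For all $A\in\mathcal V_{N+1}$, the commutator formula gives
$$[\Lambda,A_{(n)}]=(\Lambda A)_{(n)}-(n+1)A_{(n)}.\tag{9}$$

*Step 3: affine currents.* Choose lifts $\tilde a$ of weight $1$ of the vectors $a\in\mathfrak g\subset\mathcal V_N$, linearly in $a$. Then $\Lambda\tilde a=\tilde a+\hbar^Nv_a$ with $v_a\in V_{N+1}$. Since $\Lambda$ acts on $\hbar^Nv_a$ by $N+1$, the vectors
$$\hat a=\tilde a-\hbar^Nv_a/N$$
satisfy $\Lambda\hat a=\hat a$. For $n\ge0$ consider
$$\varepsilon=\hat a_{(n)}\hat a'-\delta_{n,0}\widehat{[a,a']}-\delta_{n,1}c\,(a,a')\mathbf 1 .$$
By (9), $\Lambda\varepsilon=(1-n)\varepsilon$. On the other hand, $\varepsilon$ has weight $1-n$ and vanishes modulo $\hbar^N$. So it lies in $\hbar^NV_{N+1-n}$, where $\Lambda$ acts by $N+1-n$. Hence $\varepsilon=0$.

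Thus $a\mapsto\hat a$ extends to a graded homomorphism $V\otimes_RR_{N+1}\to\mathcal V_{N+1}$ lifting the given one. It is bijective by Proposition 7. ∎

The images of the generators of the $\mathcal V_N$ are the vectors $H_i,X_i^\pm$ of Theorem 1. They have weight $1$, so they lie in $\prod_n\hbar^nV_{n+1}$.

By Propositions 5 and 10, in both cases (2) identifies $\mathcal C$ with the category of smooth $\hat{\mathfrak g}$-modules over the rings $R_N$. So the natural operators on $\mathcal C$ form the algebra $\widetilde U[[\hbar]]$, which has no $\hbar$-torsion.

## 8. The Serre relations

The following proposition completes the proof of Theorem 1.

**Proposition 11.** *An object of $\mathcal C'$ satisfies (Q5) if and only if it lies in $\mathcal C$.*

*Proof.* *Objects of $\mathcal C$ satisfy (Q5).* We compute in $\widetilde U[[\hbar]]$. Let $\pi(z_1,\dots,z_m,w)$ be a Laurent polynomial symmetric in the $z_r$. Let $\Sigma(\pi)$ be the mode of $\pi\Sigma$ with all indices zero.

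The zero modes $h_{k,0},x_{k,0}^\pm$ satisfy the relations of $U_q(\mathfrak g)$, respectively $U(\mathfrak g)$, other than the Serre relations. The element $\Sigma(1)$ is $m!$ times the usual Serre element. It therefore commutes with all $x_{k,0}^\mp$, by the standard computation [Ja, Ch. 4] and its classical version.

If $\Sigma(1)\neq0$, its leading $\hbar$-coefficient has weight $\pm(m\alpha_i+\alpha_j)$ and is killed by all $\operatorname{ad}e_k^\mp$. The adjoint action of $\mathfrak g$ on each $U/Ut^p\mathfrak g[t]$ is locally finite, so this contradicts (D). Hence $\Sigma(1)=0$.

Now we use Levendorskii's shift argument [Le]. Modulo $\hbar^N$, the $\pi$ with $\Sigma(\pi)=0$ form an $R_N$-module containing $1$. Commuting with $h_{k,n}$ and using (Q2) shows that this module is stable under multiplication by a symmetric Laurent polynomial congruent modulo $\hbar$ to
$$b_{ki}(z_1^n+\dots+z_m^n)+b_{kj}w^n .$$
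Take $k\in\{i,j\}$ and $n\in\mathbb Z$. Since $b_{ii}b_{jj}\ne b_{ij}^2$, these multipliers generate the ring of all $\pi$ modulo $\hbar$, hence also modulo $\hbar^N$. As $\Sigma$ is symmetric in the $z_r$, we get $\Sigma=0$.

*Modules satisfying (Q5) lie in $\mathcal C$.* On any object of $\mathcal C'$, each product of currents in $\Sigma$ equals $\mathcal N$ times a rational function, expanded according to the order of the factors. Each of these functions is $\prod_r(z_r-w)^{-1}$ modulo $\hbar$. So $\Sigma=\Theta\mathcal N$ for a universal scalar distribution $\Theta$ with
$$\Theta\equiv m!\prod_r(\iota_{z_r,w}-\iota_{w,z_r})(z_r-w)^{-1}\pmod\hbar .$$
Taking residues, and applying Taylor's formula to $\Omega$, gives
$$\operatorname{Res}_{z_1}\cdots\operatorname{Res}_{z_m}\Sigma=m!\,\Omega(w)+\hbar\,Q(w),\tag{10}$$
where the modes of $Q$ are natural operators on $\mathcal C'$. On $\mathcal C$ we have $\Sigma=\Omega=0$, so $\hbar Q=0$ in $\widetilde U[[\hbar]]$. Hence $Q$ vanishes on $\mathcal C$.

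Let $M\in\mathcal C'$ satisfy (Q5). Let $M'$ be the submodule generated by the images of the modes of all the fields $\Omega$. Then $M/M'\in\mathcal C$, so the modes of $Q$ map $M$ into $M'$. By (10), $M'\subset\hbar M'$. Since $\hbar$ is nilpotent, $M'=0$. ∎

The identification of modules is $R_N$-linear and preserves the underlying spaces. It therefore identifies the algebras of natural operators with their topologies, both over $R$ and at each fixed level. Modulo $\hbar$, formula (2) is the identity. This proves Theorem 1. ∎

## 9. Proofs of the corollaries

*Corollary 2.* The centre of $\widetilde U_\ell[[\hbar]]$ is $Z(\widetilde U_\ell)[[\hbar]]$. By the Feigin–Frenkel theorem [Fr, Chs. 4 and 8], $Z(\widetilde U_\ell)=\mathbb C$ at noncritical levels. At the critical level it is $\operatorname{Fun}\operatorname{Op}_{{}^L\mathfrak g}(D^\times)$, and the bracket
$$\{y,y'\}=\kappa^{-1}[\tilde y,\tilde y']\bmod\kappa,$$
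defined using arbitrary lifts, is that of the classical $W$-algebra. The isomorphism of Theorem 1 is $\mathbb C[c]$-linear, so it preserves this bracket. ∎

*Corollary 3.* At every level there is a vertex algebra homomorphism from $V/(c-\ell)V$ to the stated free field algebra [Fr, Ch. 6]. Apply it to the vectors occurring in (1) for $v=H_i,X_i^\pm$, and substitute the resulting fields in (2). ∎

*Corollary 4.* Both completions are isomorphic to $\widetilde U_\ell[[\hbar]]$. In the rational case $H_i(z)\mathbf 1$ and $X_i^\pm(z)\mathbf 1$ are regular in $z$. By (2), all nonnegative modes of $h_i$ and $x_i^\pm$ therefore kill $\mathbf 1\in\bar V[\hbar]/(\hbar^N)$. This gives a map
$$\mathcal U_N/(I_0+\kappa\mathcal U_N)\to\bar V[\hbar]/(\hbar^N).$$
It is bijective modulo $\hbar$ and its target is free over $\mathbb C[\hbar]/(\hbar^N)$, so it is bijective.

The vectors killed by all nonnegative modes are the images of $\mathbf 1$ under endomorphisms of this module. By Theorem 1, these endomorphisms are the same for $\mathcal U_N$ and for $\hat{\mathfrak g}$ over $R_N$. So the vectors form $\mathfrak z(\hat{\mathfrak g})[\hbar]/(\hbar^N)$. Now pass to the limit over $N$. ∎
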